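# On Mazur's dimension conjecture for number fields with one complex place

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field of any degree with exactly one complex place. We prove that the fixed-determinant deformation ring of an odd two-dimensional mod $p$ representation of $G_K$ is a complete intersection of Krull dimension $2[K:\mathbb Q]$, as the Euler characteristic predicts. We assume that $p$ lies outside an explicit finite set, that the Taylor–Wiles hypothesis holds, and that the representation is unobstructed at the places above $p$. We also prove the nearly ordinary analogue, and upper bounds over every number field which is not totally real. The proof intersects the deformation space with a potentially crystalline locus. Potential automorphy of an induced representation then shows that the intersection is Artinian.

## 1. Introduction

Zhang [Zha24], building on Pan [Pan22], has completed the proof of the odd regular two-dimensional Fontaine–Mazur conjecture over $\mathbb Q$ for $p>2$. The main step determines the dimension of a deformation space.

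**Theorem 1.0.1** ([Zha24, Theorem 1.0.3]). *Let $1+\bar\chi$ be a totally odd residual pseudo-representation satisfying the hypotheses of loc. cit. Over a suitable abelian totally real field $F_1$, every component of its fixed-determinant pseudo-deformation ring of dimension at least $1+2[F_1:\mathbb Q]$ is pro-modular, and has exactly that dimension.*

In [Zha25] this is applied to Mazur's dimension conjecture over $\mathbb Q$. These results, like the recent modularity theorems of [Tho26] and [DT26], concern totally real fields, where a deformation ring can be compared with a Hecke algebra. Here we allow complex places. In particular we allow fields which are neither totally real nor CM, over which no general construction of automorphic Galois representations is known.

Let $K$ be a number field of degree $d=r_1+2r_2$, and let $F$ be its maximal totally real subfield. Let $\Sigma$ be a finite set of finite places containing those above $p$, and let $\bar\rho:G_{K,\Sigma}\to \mathrm{GL}_2(\mathbb F)$ be continuous. We consider the following hypotheses.

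- **(H1)** $p\ge 7$, $p>[K:F]$, and $p$ is unramified in $K$.
- **(H2)** $\bar\rho|_{G_{K(\zeta_p)}}$ is absolutely irreducible.
- **(H3)** $\det\bar\rho(c)=-1$ for every complex conjugation $c\in G_K$.

Let $R$ be the universal deformation ring of $\bar\rho$ with a fixed determinant and no local conditions at $\Sigma$. Obstruction theory gives
$$\dim R\ \ge\ 1+2r_1+3r_2=1+2d-r_2 .$$
By the dimension conjecture, which goes back to [Maz89], we mean the assertion that equality holds. Put
$$h=\sum_{v\mid p}\dim_{\mathbb F}H^2(G_{K_v},\operatorname{ad}^0\bar\rho).$$
Under (H1), local duality shows that $h=0$ unless some $\bar\rho|_{G_{K_v}}$ is a twist of $\left(\begin{smallmatrix}1&*\\0&\omega\end{smallmatrix}\right)$.

**Theorem 1.0.2.** *Suppose that $K$ has exactly one complex place, that (H1)–(H3) hold, and that $h=0$. Then $R$ is a complete intersection of Krull dimension $2d$.*

Neither $\bar\rho$ nor any of its lifts is assumed to be automorphic. The theorem follows from a bound valid for any number of complex places.

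**Theorem 1.0.3.** *Suppose that $K$ is not totally real and that (H1)–(H3) hold. Then $\dim R\le 2d+h$.*

Now suppose that for every $v\mid p$ we are given a $G_{K_v}$-stable line in $\bar\rho$, with character $\bar\theta_{v,1}$ and quotient character $\bar\theta_{v,2}$, and that $\bar\theta_{v,1}/\bar\theta_{v,2}\neq \mathbf 1,\omega$. Let $R^{\mathrm{ord}}$ be the quotient of $R$ over which these lines lift to stable direct summands. The characters on the lifted lines make it an algebra over
$$\Lambda=\mathcal O\Big[\Big[\prod_{v\mid p}(1+p\,O_{K_v})\Big]\Big]\cong\mathcal O[[x_1,\dots,x_d]].$$
Such rings were studied over arbitrary number fields by Calegari and Mazur [CM09]. The next result is a Galois counterpart of Hida's conjecture [Hid94] on the dimension of nearly ordinary Hecke algebras.

**Theorem 1.0.4.** *Suppose that $K$ is not totally real and that (H1)–(H3) hold. Then $R^{\mathrm{ord}}$ is a finite torsion $\Lambda$-module. If $K$ has exactly one complex place, then $R^{\mathrm{ord}}$ is a complete intersection of dimension $d$.*

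Over totally real fields, the same method shows that the dimension $1+2d$ forces oddness when $h=0$ and the residual image is large.

**Theorem 1.0.5.** *Suppose that $K$ is totally real, that $p\ge 11$ is unramified in $K$, and that $\operatorname{ad}^0\bar\rho|_{G_{K(\zeta_p)}}$ is absolutely irreducible. If $\bar\rho$ is even at some real place, then $\dim R\le 2d+h$.*

**Remark 1.0.6.** These results stop short of the full conjectures in the following ways.

1) Mazur's conjecture is often stated for $R/\varpi$, and it then includes flatness over $\mathcal O$. We do not prove flatness.

2) If $r_2\ge2$, or if $\bar\rho$ is even at a real place, our upper bound exceeds the expected dimension. For an even representation of $G_{\mathbb Q}$ with $h=0$ we obtain $\dim R\le2$, where $1$ is expected.

3) We prove no new modularity theorem, and nothing about the Fontaine–Mazur conjecture for even representations with equal Hodge–Tate weights.

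We now describe the proof and its sources. The usual comparison with Hecke algebras meets two obstacles. There is no known map from $R$ to a Hecke algebra over a general $K$, and geometric points are not expected to be dense in $\operatorname{Spec}R$. We use their scarcity instead, in three steps.

1) **Intersection with a local locus.** We choose potentially diagonalizable local families whose Hodge–Tate gaps are different at different embeddings of $K$. Imposing them lowers the dimension by at most $2d+h$, so it suffices to show that the resulting quotient of $R$ is Artinian. This plays the part of the intersection with the ordinary locus in [Pan22] and [Zha24]. The combination of a dimension estimate with a finiteness theorem comes from Khare and Wintenberger [KW09].

2) **Induction to a CM field.** After a finite twist, we induce a deformation of $\bar\rho$ to a CM quadratic extension of $F$. The result is polarized and residually irreducible, and our choice of gaps makes it regular. The theorems of [BLGGT] then exclude one-dimensional primes of characteristic $p$, and they make those of characteristic zero potentially automorphic. Applying potential automorphy to an auxiliary representation in order to prove non-existence is Calegari's idea [Cal11], [Cal12]. It is used for finiteness in [AC14].

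3) **An obstruction to automorphy.** A regular polarizable automorphic Galois representation can only be induced from a CM field. This principle is due to Patrikis [Pat19] and Patrikis–Taylor [PT15], and we prove the form that we need. It settles the case where $K$ is not CM. When $K$ is CM we use Clozel's purity lemma instead.

Section 2 contains the commutative algebra and constructs the local families. Section 3 recalls the results of [BLGGT] and draws two consequences. Section 4 constructs the induced representation and proves the main proposition. The theorems are deduced in Section 5.

### 1.1. Notations

Throughout, $p$ is odd, and $\mathcal O$ is the ring of integers of a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field $\mathbb F$. We enlarge $\mathcal O$ whenever convenient, which affects none of our statements. A CNL algebra is a complete noetherian local $\mathcal O$-algebra with finite residue field.

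We write $\varepsilon$ for the cyclotomic character, of Hodge–Tate weight $-1$, and $\omega$ for its reduction. Teichmüller lifts are denoted by $[\,\cdot\,]$. CM fields are totally imaginary, and $E^+$ is the maximal totally real subfield of a CM field $E$. For $v\mid p$ we put $f_v=[K_v:\mathbb Q_p]$.

Since $p$ is odd, twisting identifies the deformation rings attached to different determinants. We therefore take the determinant to be
$$\chi=\varepsilon^{-1}\chi_0,\qquad \chi_0=[\omega\det\bar\rho].$$
Hypothesis (H3) says that $\chi_0$ is trivial on complex conjugations. We fix a representative $\rho^{\mathrm{univ}}:G_{K,\Sigma}\to\mathrm{GL}_2(R)$ of the universal deformation.

## 2. Galois deformation theory

This section gives the lower bounds for the global rings and constructs the local loci with which we intersect them.

### 2.1. Dimension estimates

**Proposition 2.1.1.** *Assume (H1)–(H3). Then $R$ and $R^{\mathrm{ord}}$ have presentations $\mathcal O[[x_1,\dots,x_a]]/(g_1,\dots,g_b)$ with $a-b=2d-r_2$ and $a-b=d-r_2$, respectively.*

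*Proof.* For $R$, take $a$ and $b$ to be the dimensions of $H^1$ and $H^2$ of $G_{K,\Sigma}$ with coefficients in $\operatorname{ad}^0\bar\rho$. The Euler characteristic formula gives $a-b=2r_1+3r_2$.

For $R^{\mathrm{ord}}$, write $h^i_v=\dim H^i(G_{K_v},\operatorname{ad}^0\bar\rho)$. At $v\mid p$, the groups $H^2(G_{K_v},\mathbb F)$ and $H^2(G_{K_v},\bar\theta_{v,1}/\bar\theta_{v,2})$ vanish. The ordinary lifting ring is therefore formally smooth. It has relative dimension $3+2f_v$: one parameter for the line, $1+f_v$ for its character, and $1+f_v$ for the cocycle. The corresponding subspace $L_v\subset H^1(G_{K_v},\operatorname{ad}^0\bar\rho)$ has dimension $h^0_v+2f_v$.

At the other places of $\Sigma$, let $L_v$ be the whole of $H^1$, of dimension $h^0_v+h^2_v$. By [Bö07], there is a presentation with $h^1_L$ generators and $h^1_{L^\perp}+\sum_{v\in\Sigma,\,v\nmid p}h^2_v$ relations. By (H2), neither $\operatorname{ad}^0\bar\rho$ nor $\operatorname{ad}^0\bar\rho(1)$ has global invariants. The Greenberg–Wiles formula now gives $a-b=2d-r_1-3r_2=d-r_2$. ∎

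**Lemma 2.1.2.** *Let $P$ be a power series ring over $\mathcal O$, let $I\subset P$ be a proper ideal, and let $P\to B$ be a local map to a CNL algebra with the same residue field. Then*
$$\dim B/IB\ \ge\ \dim B-(\dim P-\dim P/I).$$

*Proof.* Write $B=Q/J$ with $Q=P[[y_1,\dots,y_s]]$. Since $Q$ is regular, Serre's intersection inequality [Ser00, V.B.6] gives
$$\dim Q/(IQ+J)\ge\dim Q/IQ+\dim Q/J-\dim Q.$$
This is the assertion. ∎

### 2.2. Potentially diagonalizable families

We use potential diagonalizability in the sense of [BLGGT, §1.4]. We need the following facts from there.

- The property does not depend on the choice of lattice.
- It holds for a potentially crystalline representation with a full invariant flag.
- If it holds at one characteristic-zero point of an irreducible component of a potentially crystalline lifting ring, then it holds at all of them.

In the last case we call the component potentially diagonalizable.

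**Definition 2.2.1.** Let $k/\mathbb Q_p$ be finite. A *diagonalizable family* is a continuous representation $\varrho:G_k\to\mathrm{GL}_n(B)$ over an $\mathcal O$-flat CNL algebra, whose specializations to $\overline{\mathbb Z}_p$

- are potentially diagonalizable,
- have the same labelled Hodge–Tate weights, and
- become crystalline over a common finite extension of $k$.

The family is *regular* if the weights at each embedding are distinct.

Diagonalizable families are preserved by restriction, by finite order twists, and by direct sums over completed tensor products. They are preserved by algebraic representations of $\mathrm{GL}_n$, since these induce maps of crystalline lifting rings and take sums of characters to sums of characters. They are also preserved by induction, which becomes a direct sum of conjugates over a Galois extension.

**Lemma 2.2.2.** *Let $(B,\varrho)$ be a diagonalizable family, and let $B\to A$ be a local map to a CNL domain. Then $\varrho\otimes_BA$ lies on a potentially diagonalizable component of a potentially crystalline lifting ring.*

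*Proof.* The map factors through the quotient $B'$ of $B$ by a minimal prime. This is an $\mathcal O$-flat domain, so its $\overline{\mathbb Z}_p$-points are Zariski dense. The map from the lifting ring to $B'$ therefore factors through a potentially crystalline quotient [Kis08], and then through one of its irreducible components. That component contains the $\overline{\mathbb Z}_p$-points of $B'$. ∎

From now on $p\geq 7$ is unramified in $K$. We fix **pairwise distinct** positive integers $a_\sigma$, indexed by the embeddings $\sigma:K\to\overline{\mathbb Q}_p$ and all divisible by $\prod_{v\mid p}(p^{f_v}-1)$. By local class field theory, for each $v\mid p$ there is a crystalline character $\lambda_v$ of $G_{K_v}$ with weights $-a_\sigma$ and with $\lambda_v\equiv1\pmod p$.

We say that a rank two representation of $G_{K_v}$ has *weight $\mathbf a$* if its Hodge–Tate weights at each $\sigma$ above $v$ are $\{-a_\sigma,\,a_\sigma+1\}$.

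**Lemma 2.2.3.** *Let $\theta$ be a de Rham character of $G_{K_v}$ with weights $-a_\sigma$. Then every representation $\left(\begin{smallmatrix}\theta&*\\0&\chi\theta^{-1}\end{smallmatrix}\right)$ is potentially diagonalizable of weight $\mathbf a$. It is crystalline over any finite extension $k$ over which $\theta$ and $\chi$ are crystalline.*

*Proof.* All weights of $\theta^2\chi^{-1}$ are at most $-3$. Hence its $H^0$ and $H^2$ over $k$ vanish, and $H^1_f$ and $H^1$ both have dimension $[k:\mathbb Q_p]$. So the extension is crystalline over $k$, and it has a full invariant flag. ∎

**Proposition 2.2.4.** *For $v\mid p$, the fixed-determinant lifting ring $R_v^\square$ of $\bar\rho|_{G_{K_v}}$ has an $\mathcal O$-flat quotient $B_v$ of dimension $4+f_v$, over which the universal lifting is a diagonalizable family of weight $\mathbf a$.*

*Proof.* Potentially crystalline lifting rings of regular weight with fixed determinant are equidimensional of dimension $4+f_v$, by [Kis08, Theorem 3.3.8] and unramified twisting. It is therefore enough to find one potentially diagonalizable lift of weight $\mathbf a$ and determinant $\chi$. We then take for $B_v$ the component through it.

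*Case 1: $\bar\rho|_{G_{K_v}}$ is absolutely irreducible.* It is induced from a character of the unramified quadratic extension of $K_v$. Lift this character to a de Rham character $\theta$ with weights $-a_\sigma$ and $a_\sigma+1$ at the two embeddings above each $\sigma$. The character $\chi/\det\operatorname{Ind}\theta$ is potentially unramified and residually trivial. Twisting $\operatorname{Ind}\theta$ by its square root gives the required lift.

*Case 2: $\bar\rho|_{G_{K_v}}$ is an extension of $\bar\theta_2$ by $\bar\theta_1$, with class $b$.* Put $\theta=[\bar\theta_1]\lambda_v\kappa$, where $\kappa$ is a potentially unramified, residually trivial character to be chosen. By Lemma 2.2.3, it suffices to lift $b$ to $H^1(G_{K_v},\mathcal O(\theta^2\chi^{-1}))$. If $\bar\theta_1/\bar\theta_2\ne\omega$, there is no obstruction and we take $\kappa=1$.

Otherwise $\theta^2\chi^{-1}=\varepsilon\nu$, where $\nu=\lambda_v^2\kappa^2$. Write $\nu\equiv1+\varpi^s\alpha\pmod{\varpi^{s+1}}$ with $0\ne\alpha\in H^1(G_{K_v},\mathbb F)$. The kernel of
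$$H^1(G_{K_v},\mathbb F)\longrightarrow H^1\big(G_{K_v},(\mathcal O[1/p]/\mathcal O)(\nu^{-1})\big)$$
is the line spanned by $\alpha$. By Tate duality, $b$ lifts if and only if $\alpha\cup b=0$.

Assume $\zeta_p\in\mathcal O$, and let $\alpha_{\mathrm{ur}}$ be a non-zero unramified class. Note that $\nu\equiv\kappa^2\pmod p$.

- If $\alpha_{\mathrm{ur}}\cup b=0$, let $\kappa^2$ be unramified of order $p$. Then $\alpha$ is a multiple of $\alpha_{\mathrm{ur}}$.
- If $\alpha_{\mathrm{ur}}\cup b\neq0$, let $\kappa^2$ be the product of a ramified character of order $p$ and the unramified character sending Frobenius to $1+(\zeta_p-1)u$. Then $\alpha$ is a fixed ramified class plus a multiple of $\alpha_{\mathrm{ur}}$, and every multiple occurs as $u\in\mathcal O$ varies. For a suitable $u$ we have $\alpha\cup b=0$. ∎

## 3. Potential automorphy

We state the automorphic input and deduce one result in characteristic $p$ and one in characteristic zero.

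### 3.1. Polarized representations in characteristic $p$

Let $E$ be a CM field. Let $\mu:G_{E^+}\to\mathcal O^\times$ be a finitely ramified de Rham character with $\mu(c)=-1$ for all complex conjugations $c$.

We call $r:G_E\to\mathrm{GL}_n(A)$ *$\mu$-polarized* if $\operatorname{Ind}_{G_E}^{G_{E^+}}r$ is given a perfect alternating pairing with multiplier $\mu$, for which $r$ is Lagrangian. The pairing $(x,y)\mapsto\langle x,cy\rangle$ on $r$ is then symmetric. So this is the totally odd polarization of [BLGGT], or equivalently an extension of $r$ to their group $\mathcal G_n$ with multiplier $\mu$.

We impose the following condition on the residual representation $\bar r$.

> **(★)** We have $\zeta_p\notin E$, the restriction $\bar r|_{G_{E(\zeta_p)}}$ is absolutely irreducible, and $p\ge2(e+1)$. Here $e$ is the largest dimension of an absolutely irreducible constituent of $\bar r$ for the subgroup of $\bar r(G_E)$ generated by its elements of $p$-power order.

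A *local datum* consists of two things. The first is a finite set $S$ of finite places of $E^+$, all split in $E$, containing the places above $p$ and those at which $E/E^+$, $\mu$ or $\bar r$ is ramified. The second is, for each $w\in S$, an irreducible component $C_w$ at a chosen place of $E$ above $w$:

- for $w\nmid p$, a component of the lifting ring of $\bar r$;
- for $w\mid p$, a potentially diagonalizable component of a potentially crystalline lifting ring of regular weight.

Lifting rings away from $p$ are $\mathcal O$-flat by [Sho18, Theorem 2.5]. We enlarge $\mathcal O$ so that the generic fibres of all components are geometrically irreducible. A $\mu$-polarized lift *has type* $(C_w)$ if it is unramified outside $S$ and lies on each $C_w$.

By *automorphic* we mean attached to a regular algebraic polarizable cuspidal automorphic representation.

**Theorem 3.1.1** ([BLGGT]). *Let $\bar r$ be $\mu$-polarized and satisfy (★).*

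1) *Let $r$ be a finitely ramified $\mu$-polarized lift to $\overline{\mathbb Z}_p$ which is regular and potentially diagonalizable above $p$. Then $r$ becomes automorphic over a CM extension $E'/E$, which may be taken linearly disjoint from any given finite extension of $E$.*

2) *For every local datum, $\bar r$ has a lift to $\overline{\mathbb Z}_p$ of type $(C_w)$.*

3) *If some lift of type $(C_w)$ is automorphic, then the universal deformation ring of type $(C_w)$ is finite over $\mathcal O$.*

*Proof.* Part (1) is Theorem 4.5.1 of [BLGGT]. Part (2) is Theorem 4.3.1, applied to local lifts lying on $C_w$ and on no other component. Part (3) is Theorem 2.3.2, which is due to Thorne; the adequacy required there follows from (★) by Proposition 2.1.2 of [BLGGT]. ∎

**Corollary 3.1.2.** *Let $r:G_E\to\mathrm{GL}_n(\mathbb F[[T]])$ be finitely ramified and $\mu$-polarized, with $\bar r$ satisfying (★). Suppose that at every place above $p$ it is a specialization of a regular diagonalizable family. Then $r$ has finite image.*

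*Proof.* All extensions below are taken linearly disjoint from the field cut out by $\bar r$ and $\zeta_p$, so that (★) persists. By weak approximation, after a totally real quadratic base change we may assume that the places above $p$ and all ramified places split in $E/E^+$. By Lemma 2.2.2, there is then a local datum $(C_w)$ such that $r$ has type $(C_w)$.

By parts (2) and (1) of Theorem 3.1.1, there is a lift $r_0$ of this type in characteristic zero which becomes automorphic over a CM extension $E'$. At each place $w'$ above $w$, restriction maps $C_w$ into an irreducible component $C_{w'}$ of the corresponding lifting ring. Thus $r|_{G_{E'}}$ and $r_0|_{G_{E'}}$ both have type $(C_{w'})$.

By part (3), the deformation ring of this type is finite over $\mathcal O$. Its map to $\mathbb F[[T]]$ therefore factors through the residue field. Hence $r|_{G_{E'}}$ is conjugate to $\bar r|_{G_{E'}}$. ∎

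### 3.2. Imprimitive automorphic Galois representations

**Proposition 3.2.1.** *Let $E$ be a CM field and let $r:G_E\to\mathrm{GL}(V)$ be automorphic. Suppose that $V=\bigoplus_{x\in X}V_x$, where the $V_x$ are non-zero subspaces permuted by $G_E$. Then there is a CM field $M\supset E$ such that $G_M$ acts trivially on $X$.*

*Proof.* By [BLGGT, Theorem 2.1.1] and [Clo90], $r$ belongs to a compatible system of semisimple representations $r_\iota$, indexed by isomorphisms $\iota:\overline{\mathbb Q}_\ell\cong\mathbb C$. Each is Hodge–Tate above $\ell$, with distinct weights at every embedding. The Frobenius polynomials have coefficients in a fixed number field $M_0$, and their roots are Weil numbers.

Let $\mathbf G_\iota$ be the Zariski closure of the image of $r_\iota$. The Hodge–Tate decomposition defines a cocharacter $\xi$ of $\mathbf G_\iota^\circ$ over $\mathbb C_\ell$ [Ser79]. Its weights on $r_\iota$ are distinct.

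**Step 1.** *A polynomial identity.* Put $N=|X|!$. For a matrix $y$, let $\Delta(y)$ be the discriminant of the characteristic polynomial of $y^N$.

If $g\in G_E$ moves $x\in X$, then $g^N$ acts on $V_x$ and on $V_{gx}$ by conjugate operators. Hence $\Delta(r(g))=0$. The elements acting non-trivially on $X$ form an open and closed subset of $G_E$, stable under conjugation. By compatibility and Chebotarev's theorem, $\Delta\circ r_\iota$ vanishes on this subset for every $\iota$.

The Zariski closure of the image of an open subgroup contains $\mathbf G_\iota^\circ$. We conclude:
$$\text{if $g$ acts non-trivially on $X$, then $\Delta$ vanishes on } r_\iota(g)\,\mathbf G_\iota^\circ. \tag{3.1}$$

**Step 2.** *The field $M$.* The image of $r$ is defined over a finite extension of $\mathbb Q_p$. So there is an integer $N_0$ which kills every root of unity occurring as a ratio of two eigenvalues of some $r(g)$.

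The condition that $y^{N_0}$ have distinct eigenvalues is Zariski open, and it holds for $y=\xi(z)$ with $z$ generic. Hence it holds at some $r(g)$, and then at some $r(\mathrm{Frob}_{w_0})$. All positive powers of this Frobenius element have distinct eigenvalues.

Let $M$ be the Galois closure over $\mathbb Q$ of the field generated by $E$, $M_0$ and the eigenvalues of $\mathrm{Frob}_{w_0}$. A Weil number generates a totally real or CM field. Therefore $M$ is CM.

**Step 3.** *Primes split in $M$.* Let $\ell$ split completely in $M$, with $w_0\nmid\ell$, and choose $\iota:\overline{\mathbb Q}_\ell\cong\mathbb C$. Then $r_\iota$ has traces in $\mathbb Q_\ell$, and $r_\iota(\mathrm{Frob}_{w_0})$ has distinct eigenvalues in $\mathbb Q_\ell$. By [BLGGT, Lemma A.1.5], we may assume that $r_\iota$ takes values in $\mathrm{GL}_n(\mathbb Q_\ell)$, with $r_\iota(\mathrm{Frob}_{w_0})$ diagonal.

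Some power of this matrix lies in $\mathbf G_\iota^\circ$, hence in a maximal torus of $\mathbf G_\iota^\circ$. Since its eigenvalues are distinct, this torus consists of diagonal matrices. Thus $\mathbf G_\iota^\circ$ is split over $\mathbb Q_\ell$, and $\xi$ is conjugate under $\mathbf G_\iota^\circ(\mathbb C_\ell)$ to a cocharacter defined over $\mathbb Q_\ell$.

Take $\xi$ to be the Hodge–Tate cocharacter at a place of $E$ above $\ell$, and let $g$ lie in the decomposition group $G_{\mathbb Q_\ell}$ of that place. By the last paragraph, ${}^g\xi=b\,\xi\,b^{-1}$ for some $b\in\mathbf G^\circ_\iota(\mathbb C_\ell)$. The semilinear action of $g$ preserves the Hodge–Tate decomposition, so
$$r_\iota(g)\,{}^g\xi\,r_\iota(g)^{-1}=\xi .$$
Hence $y=r_\iota(g)b$ commutes with $\xi$, and is diagonal in the eigenbasis of $\xi$. As the weights of $\xi$ are distinct, $\Delta(y\,\xi(z))\ne0$ for generic $z$. By (3.1), $g$ acts trivially on $X$.

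This holds for the decomposition groups above almost all primes which split completely in $M$. By Chebotarev's theorem, $G_M$ acts trivially on $X$. ∎

## 4. The induced representation

In this section we assume (H1)–(H3), and we put $t=[K:F]$. We attach a polarized representation of dimension $2t$ to each deformation of $\bar\rho$, and apply Section 3 to it.

### 4.1. Construction

Choose an imaginary quadratic field $E_0$ in which $p$ splits, and which is not contained in the Galois closure over $\mathbb Q$ of the field cut out by $\bar\rho$ and $\zeta_p$. Put $E=FE_0$ and $L=KE_0$. Let $\mathrm{Ver}:G_K^{\mathrm{ab}}\to G_L^{\mathrm{ab}}$ be the transfer.

**Lemma 4.1.1.** *There is a finite order character $\psi$ of $G_L$ such that $\psi\circ\mathrm{Ver}=\chi_0^{-1}$ and such that $\bar r=\operatorname{Ind}_{G_L}^{G_E}(\bar\rho\otimes\bar\psi)$ satisfies (★).*

*Proof.* Let $D_K\subset C_K$ and $D_L\subset C_L$ be the identity components of the idele class groups. The kernel of $\mathrm{Ver}$ is
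$$(D_L\cap C_K)/D_K=\widehat H^0(\operatorname{Gal}(L/K),D_L).$$
This group is generated by the classes of $-1$ at the real places of $K$ [NSW08, §VIII.2], that is, by complex conjugations. By (H3), $\chi_0^{-1}$ factors through the image of $\mathrm{Ver}$. Extend it to a finite order character $\psi_0$ of $G_L$.

Choose an odd prime $q$ which splits completely in the Galois closure over $\mathbb Q$ of the field cut out by $\bar\rho$, $\psi_0$ and $\zeta_p$. Choose a quadratic character $\eta$ of $G_K$ which is ramified at exactly one place $\mathfrak q$ above $q$. Put $\psi=\psi_0\cdot\eta|_{G_L}$. Since $\eta|_{G_L}\circ\mathrm{Ver}=\eta^2=1$, we still have $\psi\circ\mathrm{Ver}=\chi_0^{-1}$.

The space of $\bar r$ is a sum of $t$ planes, indexed by $X=\operatorname{Hom}_F(K,\overline{\mathbb Q})$. By (H1) and the choice of $E_0$, the fields $K$ and $E(\zeta_p)$ are linearly disjoint over $F$. Thus $G_{E(\zeta_p)}$ permutes the planes transitively.

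An inertia group above $\mathfrak q$ lies in $G_{E(\zeta_p)}$. It contains an element acting by $-1$ on one plane and trivially on the others. Hence the projectors onto the planes lie in the span of $\bar r(G_{E(\zeta_p)})$, and every stable subspace is the sum of its intersections with the planes. The stabilizer $G_{L(\zeta_p)}$ of the first plane acts absolutely irreducibly on it, by (H2) and the choice of $E_0$. So $\bar r|_{G_{E(\zeta_p)}}$ is absolutely irreducible.

Since $p>t$, elements of $p$-power order preserve every plane. Therefore $e\le2$ and $p\ge2(e+1)$. Finally, $\zeta_p\notin E$ because $p$ is unramified in $E$. ∎

Fix such a $\psi$. For a deformation $\rho$ of $\bar\rho$ with determinant $\chi$, define
$$r(\rho)=\operatorname{Ind}_{G_L}^{G_E}(\rho\otimes\psi).$$

**Lemma 4.1.2.** 1) *The representation $r(\rho)$ is $\varepsilon^{-1}$-polarized.*

2) *Suppose that for every $v\mid p$, $\rho|_{G_{K_v}}$ is a specialization of a diagonalizable family of weight $\mathbf a$. Then at every place of $E$ above $p$, $r(\rho)$ is a specialization of a regular diagonalizable family.*

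*Proof.* 1) The representation $\operatorname{Ind}_{G_L}^{G_K}\psi$ carries a perfect symmetric pairing with multiplier $\psi\circ\mathrm{Ver}$, for which its two defining lines are isotropic. Hence $W=\rho\otimes\operatorname{Ind}_{G_L}^{G_K}\psi$ is symplectic with multiplier $\chi\chi_0^{-1}=\varepsilon^{-1}$, and $\rho\otimes\psi$ is Lagrangian in $W$.

The character $\varepsilon^{-1}$ extends to $G_F$. So $\operatorname{Ind}_{G_K}^{G_F}W$ is symplectic with the same multiplier, as the orthogonal sum of the translates of $W$. It equals $\operatorname{Ind}_{G_E}^{G_F}r(\rho)$. Since $G_F=G_EG_K$, the subspace $r(\rho)$ is a sum of Lagrangians, one in each translate of $W$.

2) Let $w\mid p$ be a place of $F$; it splits in $E$. At a place of $E$ above $w$, Mackey's formula writes $r(\rho)$ as a sum over $v\mid w$ of representations induced from finite order twists of $\rho|_{G_{K_v}}$. It is therefore a specialization of a diagonalizable family.

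At an embedding $\tau$ of $E$, the weights of this family are $-a_\sigma$ and $a_\sigma+1$, where $\sigma$ runs over the extensions of $\tau|_F$ to $K$. They are distinct because the $a_\sigma$ are distinct and positive. ∎

### 4.2. The locus of weight $\mathbf a$ is Artinian

**Proposition 4.2.1.** *Suppose that $K$ is not totally real. Let $R'$ be a quotient of $R$ such that, for every $v\mid p$, the representation $\rho^{\mathrm{univ}}|_{G_{K_v}}$ over $R'$ is a specialization of a diagonalizable family of weight $\mathbf a$. Then $R'$ is Artinian.*

*Proof.* Otherwise $R'$ has a one-dimensional prime. Let $A$ be the normalization of the quotient by this prime, and let $\rho$ be the resulting deformation over $A$. After enlarging $\mathcal O$, either $A=\mathbb F[[T]]$ or $A=\mathcal O$.

*Case 1: $A=\mathbb F[[T]]$.* By Lemmas 4.1.1 and 4.1.2 and Corollary 3.1.2, $r(\rho)$ has finite image. Then so does $\rho$, and its traces lie in $\mathbb F$. The ring $R$ is topologically generated by traces, so its image in $A$ is $\mathbb F$. This contradicts the choice of the prime.

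In the two remaining cases $A=\mathcal O$. By Theorem 3.1.1(1), $r(\rho)|_{G_{E'}}$ is attached to an automorphic representation $\Pi$, for some CM extension $E'/E$. We take $E'$ linearly disjoint from the field cut out by $\bar r$.

*Case 2: $A=\mathcal O$ and $K$ is not CM.* Apply Proposition 3.2.1 to the decomposition of $r(\rho)$ into planes indexed by $X=\operatorname{Hom}_F(K,\overline{\mathbb Q})$. It shows that $K$ is contained in a CM field. Every subfield of a CM field is totally real or CM, so this is a contradiction.

*Case 3: $A=\mathcal O$ and $K$ is CM.* Now $t=2$. Put $F'=(E')^+$ and $L'=KE'$. The extension $L'/F'$ is biquadratic. Let $c_1$ and $c_2$ be its involutions fixing $E'$ and $KF'$, respectively. Then $L'$ is a CM field with complex conjugation $c_1c_2$.

Let $s=(\rho\otimes\psi)|_{G_{L'}}$, which is irreducible. Since $r(\rho)|_{G_{E'}}$ is induced from $s$, the representation $\Pi$ is invariant under twisting by the quadratic character of $L'/E'$. By [AC89, Chapter 3], its base change to $L'$ is $\pi_0\boxplus\pi_0^{c_1}$, with $\pi_0$ cuspidal on $\mathrm{GL}_2(\mathbb A_{L'})$.

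The twist $\pi=\pi_0\otimes|\det|^{-1}$ is regular algebraic. By [HLTT16] it has a semisimple Galois representation $r_\pi$, and Chebotarev's theorem gives
$$r_\pi\oplus r_\pi^{c_1}\cong s\oplus s^{c_1}.$$
After replacing $\pi$ by $\pi^{c_1}$ if necessary, we have $r_\pi\cong s$.

For an embedding $\tau$ of $L'$, let $H_\tau$ be the pair of integers determined by the infinitesimal character of $\pi$, normalized as Hodge–Tate weights. We do not need to know that these are the weights of $r_\pi$. Comparison with $\Pi$ gives
$$H_\tau\sqcup H_{\tau c_1}=\{-a_\sigma,\ a_\sigma+1,\ -a_{\sigma'},\ a_{\sigma'}+1\},$$
where $\sigma\neq\sigma'$ are the two embeddings of $K$ above $\tau|_F$. By class field theory for the central character, the sum of the two elements of $H_\tau$ is the weight of $\det s$, which is $1$. Therefore $H_\tau$ and $H_{\tau c_1}$ are $\{-a_\sigma,a_\sigma+1\}$ and $\{-a_{\sigma'},a_{\sigma'}+1\}$ in some order. Writing $\gamma(\tau)$ for the gap of $H_\tau$, we obtain
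$$\gamma(\tau)\ne\gamma(\tau c_1).$$

On the other hand, Clozel's purity lemma [Clo90, Lemme 4.9] gives $\gamma(\tau c_1c_2)=\gamma(\tau)$ for all $\tau$. Since $\rho$ is a representation of $G_{KF'}$, the conjugate $s^{c_2}$ is a finite order twist of $s$. By strong multiplicity one, $\pi^{c_2}$ is a twist of $\pi$, so $\gamma(\tau c_2)=\gamma(\tau)$ for all $\tau$. Together these give $\gamma(\tau c_1)=\gamma(\tau)$, a contradiction. ∎

## 5. The proofs of the main theorems

We apply Proposition 4.2.1 to two quotients of $R$, and then adapt the argument to totally real fields.

### 5.1. The unrestricted case

*Proof of Theorem 1.0.3.* For $v\mid p$, the space of cocycles $Z^1(G_{K_v},\operatorname{ad}^0\bar\rho)$ has dimension $3+3f_v+h_v^2$. Hence $\widehat\bigotimes_{v\mid p}R_v^\square$ is a quotient of a power series ring $P$ over $\mathcal O$ with
$$\dim P=1+\sum_{v\mid p}(3+3f_v)+h.$$
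Let $I$ be the kernel of the surjection $P\to\widehat\bigotimes_{v\mid p}B_v$, with $B_v$ as in Proposition 2.2.4. The $B_v$ are $\mathcal O$-flat, so $\dim P/I=1+\sum_{v\mid p}(3+f_v)$. Thus
$$\dim P-\dim P/I=2d+h.$$

The restrictions of $\rho^{\mathrm{univ}}$ to the decomposition groups above $p$ define a map $P\to R$. By Proposition 4.2.1, $R/IR$ is Artinian. Lemma 2.1.2 then gives $\dim R\le2d+h$. ∎

*Proof of Theorem 1.0.2.* By Proposition 2.1.1, $R$ has a presentation with $1+a-b=2d$. By Theorem 1.0.3, $\dim R\le2d$. Hence $\dim R=2d$, and the relations form a regular sequence. ∎

**Corollary 5.1.1.** *Under the hypotheses of Theorem 1.0.2, the universal deformation ring with varying determinant is a complete intersection of dimension $2d+2+\delta$, where $\delta$ is the Leopoldt defect of $K$ at $p$. If $K$ is a complex cubic field, this dimension is $8$, the expected value.*

*Proof.* By twisting, this ring is $R\,\widehat\otimes_{\mathcal O}\,\mathcal O[[\Gamma]]$, where $\Gamma$ is the maximal abelian pro-$p$ quotient of $G_{K,\Sigma}$. The second factor is a flat complete intersection of relative dimension $1+r_2+\delta$. A complex cubic field has unit rank one, so $\delta=0$. ∎

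### 5.2. The nearly ordinary case

*Proof of Theorem 1.0.4.* The characters $\lambda_v$ define a map $\Lambda\to\mathcal O$, whose kernel $\mathfrak p$ is generated by $d$ elements.

For $v\mid p$, consider the liftings with determinant $\chi$ in which the given line lifts to a stable line, with inertia acting on it by $[\bar\theta_{v,1}]\lambda_v$. Such a lifting is given by a line, an unramified twist and a cocycle. Since $H^2(G_{K_v},\bar\theta_{v,1}/\bar\theta_{v,2})=0$, they are parametrized by a formally smooth $\mathcal O$-algebra. By Lemma 2.2.3, they form a diagonalizable family of weight $\mathbf a$.

Proposition 4.2.1 shows that $R^{\mathrm{ord}}/\mathfrak pR^{\mathrm{ord}}$ is Artinian. By the topological Nakayama lemma, $R^{\mathrm{ord}}$ is finite over $\Lambda$. Moreover $\dim R^{\mathrm{ord}}\le d<\dim\Lambda$, so it is a torsion module.

If $r_2=1$, Proposition 2.1.1 gives a presentation with $1+a-b=d$. Hence $R^{\mathrm{ord}}$ is a complete intersection of dimension $d$. ∎

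### 5.3. Totally real fields

Here the auxiliary representation is the adjoint, as in [Cal11].

*Proof of Theorem 1.0.5.* Proposition 2.2.4 does not use (H3). Define $P$ and $I$ as in Subsection 5.1. By Lemma 2.1.2, it suffices to show that $R/IR$ is Artinian. If it is not, we obtain a deformation $\rho$ over $A=\mathbb F[[T]]$ or $A=\mathcal O$, as in the proof of Proposition 4.2.1.

Choose $E_0$ as in Subsection 4.1. Put $E=KE_0$, and let $\mu$ be the quadratic character of $E/K$. The representation $r=\operatorname{ad}^0\rho|_{G_E}$ is $\mu$-polarized, because $\operatorname{ad}^0\rho$ is orthogonal and $\operatorname{Ind}_{G_E}^{G_K}\mathbf 1$ is symplectic with multiplier $\mu$. It satisfies (★), since $p\ge 11$. Above $p$, it is a specialization of a regular diagonalizable family, with weights $0$ and $\pm(2a_\sigma+1)$.

If $A=\mathbb F[[T]]$, then $r$ has finite image by Corollary 3.1.2. So does $\rho$, since its determinant has finite order. This is impossible, as in Case 1 of Proposition 4.2.1.

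If $A=\mathcal O$, then by [BLGGT, Corollary 4.5.2], the totally real form of Theorem 3.1.1(1), $\operatorname{ad}^0\rho$ becomes automorphic over a totally real field. By [CLH16], complex conjugations have trace $\pm1$ in the Galois representation attached to a regular algebraic cuspidal representation of $\mathrm{GL}_3$ over a totally real field. At a real place where $\bar\rho$ is even, the trace on $\operatorname{ad}^0\rho$ is $3$. This is a contradiction. ∎
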